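\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\define[1]{\textbf{#1}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Cat{\mathcal{A}}
\newcommand\cH{\mathcal{H}}
\newcommand\cD{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\cK{\mathcal{K}}
\newcommand\cF{\mathcal{F}}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\bc{\mathbf{c}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fp{\mathfrak{p}}
\newcommand\sT{\mathsf{T}}
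\newcommand\sS{\mathsf{S}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\Add{Add}
\DeclareMathOperator\Rem{Rem}

\title{Schur Positivity for Partitions under a Line or a Convex Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergeron and Mazin record the conjecture that the $(q,t)$-enumerator of the partitions contained in a triangular partition is Schur positive in $q$ and $t$. We prove that this holds for every Schur coefficient of the symmetric function in the shuffle theorem under any line. We then settle the conjecture of Blasiak, Haiman, Morse, Pun and Seelinger in which the line becomes a convex curve, as well as Negu\c{t}'s conjecture on generalized $q,t$-Catalan numbers. Both are true for sequences of length at most five, in the same strong form, and both are false for every greater length. The positive results come from a vanishing theorem on the flag variety. The counterexamples come from a formula over standard tableaux, and the first of them can be checked by hand.
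\end{abstract}
\maketitle

{\setcounter{tocdepth}{1}\footnotesize\tableofcontents}
\parskip=5pt

\section*{Introduction}

The $q,t$-Catalan polynomials have two layers of positivity. Their coefficients are nonnegative, because they count lattice paths. They are also nonnegative sums of Schur polynomials $s_\lambda(q,t)$, because they are characters of $GL_2$. As Catalan combinatorics was extended from staircases to rectangles, and then to the triangular partitions of \cite{BHMPS,BM}, the first layer was supplied each time by a shuffle theorem. The second has lagged behind. For the enumerator $\Cat_\tau(q,t)$ of a triangular partition $\tau$, it is Conjecture~1 of Bergeron and Mazin \cite{BM}; see \cite{PLM} for recent combinatorial work on it.

The polynomial $\Cat_\tau(q,t)$ is one Schur coefficient of a symmetric function $D_\bb\cdot 1$, indexed by a sequence $\bb=(b_1,\ldots,b_l)$, and the question makes sense for all the coefficients. For staircases the answer is due to Haiman \cite{Haiman}. In the coprime rectangular case, Galashin and Lam \cite{GLknots} treat the Catalan coefficient, and Ma \cite{Ma} realizes the whole symmetric function by means of rational Cherednik algebras. For arbitrary lines, the hook coefficients are identified with Khovanov--Rozansky homology in \cite{CGHM}. Together with the Lefschetz property of \cite{GHM}, this should already give Schur positivity of those coefficients, and thus of $\Cat_\tau(q,t)$; we claim no priority for that special case. We know of no earlier result for the remaining coefficients under a general line.

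The last step in this hierarchy replaces the line by a convex curve. Here even the first layer was open. Blasiak, Haiman, Morse, Pun and Seelinger conjectured that the Schur coefficients of $D_\bb\cdot1$ lie in $\N[q,t]$ \cite[Conj.~7.1.1]{BHMPS}. Their conjecture contains that of Negu\c{t} \cite[Conj.~1.3]{GHSR}, which concerns the Catalan coefficient for decreasing $\bb$ and is proved in \cite{GHSR} for $l\le4$. It is in turn contained in a conjecture of Galashin and Lam \cite[Conj.~1.13]{GLmonotone}.

We answer both questions. Under any line, all the coefficients are Schur positive in $q$ and $t$ (Theorem~\ref{thm_line}). The same holds under any convex curve when $l\le 5$, and under convex polygons of any length whose edges define a parabolic subgroup of finite type (Theorem~\ref{thm_finite}). For every $l\ge6$, on the other hand, all sufficiently convex sequences produce negative coefficients (Theorem~\ref{thm_negative}). Hence the three conjectures of the previous paragraph are false.

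The positive part lifts the proof in \cite{BHMPS} from characters to modules. Nonsymmetric Hall--Littlewood polynomials are replaced by Bezrukavnikov's exotic costandard sheaves \cite{Bez,MR}, taken relative to a moving alcove in the spirit of \cite{BMir}. The Cauchy identity of \cite{BHMPS} becomes a filtration; related filtrations for Iwahori groups appear in \cite{FKMO}. The link between $D_\bb$ and commuting matrices is well known \cite{GN,GNR}. For other recent geometric and categorical work in this area see \cite{BAHM,BLM}, which we do not use.

\section{Partitions under a curve}\label{sec_curve}

For $\bb\in\Z^l$, with $l\geq2$, consider the series of \cite{BHMPS}
\begin{equation}\label{def_H}
\cH_\bb:=\sum_{w\in S_l}w\left(\frac{x^\bb\prod_{i+1<j}(1-qt\,x_i/x_j)}{\prod_{i<j}(1-x_j/x_i)(1-q\,x_i/x_j)(1-t\,x_i/x_j)}\right)=\sum_\mu c_{\bb\mu}(q,t)\,\chi_\mu(x).
\end{equation}
It is expanded in powers of $q$ and $t$, and the $\chi_\mu$ are the irreducible characters of $GL_l$. The $c_{\bb\mu}$ are symmetric polynomials. By \cite[\S3]{BHMPS} one has $\omega(D_\bb\cdot1)=\sum_\mu c_{\bb\mu}\,s_\mu$, summed over partitions with at most $l$ parts. We say that $\bb$ is \define{Schur positive} if every $c_{\bb\mu}$ is a sum of Schur polynomials $s_\lambda(q,t)$. This is stronger than the property $c_{\bb\mu}\in\N[q,t]$ conjectured in \cite{BHMPS}.

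The \define{heights} of $\bb$ are $h_i:=b_{i+1}+\cdots+b_l$, for $0\le i\le l$. When $\bb\in\N^l$, we let $\tau$ be the partition with columns $h_1,\ldots,h_{l-1}$, and set
\[
\Cat_\tau(q,t):=c_{\bb,(|\bb|,0,\ldots,0)}(q,t).
\]
This depends only on $\tau$ (see Section~\ref{sec_negative}), and is the polynomial $F(b_2,\ldots,b_l)$ of \cite{GHSR}. For triangular $\tau$ it equals $\sum_{\alpha\subseteq\tau}q^{\mathrm{area}(\alpha)}t^{\mathrm{sim}(\alpha)}$, the enumerator of \cite{BM}, by the shuffle theorem and \cite[\S7.2]{BHMPS}.

\begin{definition}
A \define{profile} of $\bb$ is a real sequence $\gamma=(\gamma_0,\ldots,\gamma_l)$ such that
\[
\lfloor\gamma_i\rfloor=h_i\quad(0<i<l),\qquad \lfloor\gamma_0\rfloor\le h_0,\qquad\lfloor\gamma_l\rfloor\le h_l=0 .
\]
It is \define{exact} if both inequalities are equalities. Its \define{slopes} are $\theta_i:=\gamma_{i-1}-\gamma_i$. It is \define{linear} if $\theta_1=\cdots=\theta_l$, and \define{convex} if $\theta_1\ge\cdots\ge\theta_l$.
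\end{definition}

The triangular partition cut off by the line through $(r,0)$ and $(0,s)$ has the linear profile $\gamma_i=s-is/r$, with $l=\lfloor r\rfloor+1$ and any $h_0\ge\lfloor s\rfloor$. Likewise, the highest lattice path under a convex curve has a convex profile. We call the partitions arising in this way \define{concave}. A weakly decreasing $\bb$ has the convex profile $\gamma=h$.

Two adjustments will be useful. Replacing $\gamma_0$ by $\max(\gamma_0,h_0)$ and $\gamma_l$ by $\max(\gamma_l,0)$ makes a convex profile exact and keeps it convex. Adding a small generic positive affine function of $i$ changes neither the floors nor the differences of slopes. So we may always assume that
\begin{equation}\label{generic_profile}
\gamma_i\notin\Z\qquad{\rm and}\qquad\gamma_i-\gamma_j\notin\Z\quad(i\ne j).
\end{equation}

\begin{theorem}\label{thm_line}
Every sequence with a linear profile is Schur positive. In particular, for every triangular partition $\tau$, the polynomial $\Cat_\tau(q,t)$ and all the Schur coefficients of the corresponding $D_\bb\cdot 1$ are Schur positive in $q$ and $t$.
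\end{theorem}

A decomposition of $\{1,\ldots,l\}$ into intervals, or \define{blocks}, determines a group $P\subseteq GL_l(\C)$ of block lower triangular matrices. We say that $P$ is of \define{finite type} if it has finitely many orbits on the nilpotent matrices of its Lie algebra. These groups are classified in \cite{BB}. When all blocks have size one, $P$ is of finite type exactly when $l\le5$ \cite{Kashin,HR}.

\begin{theorem}\label{thm_finite}
Suppose that $\bb$ has an exact convex profile whose slopes are constant on each block of a group $P$ of finite type. Then $\bb$ is Schur positive.
\end{theorem}

\begin{theorem}\label{thm_negative}
For each $l\ge6$ there is $N_l>0$ with the following property. If $\bb\in\N^l$ satisfies $b_k-b_{k+1}\ge N_l$ for $2\le k\le l$, where $b_{l+1}=0$, then $\Cat_\tau(q,t)$ has a negative coefficient. One may take $N_6=200$. For instance,
\[
[q^{3103}t^{1298}]\,\Cat_\tau(q,t)=-126556\qquad{\rm when}\qquad\bb=(1200,1000,800,600,400,200),
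\]
that is, when $\tau$ has columns $3000,2000,1200,600,200$.
\end{theorem}

A strictly decreasing positive sequence does describe the highest path under a convex curve: join the points $(i,h_i)$ for $i<l$, and extend the last edge to the horizontal axis. We thus get a complete answer in terms of the length.

\begin{corollary}
The conjectures \cite[Conj.~7.1.1]{BHMPS} and \cite[Conj.~1.3]{GHSR} hold for sequences of length $l$ if and only if $l\le5$. The polynomial $\Cat_\tau(q,t)$ is Schur positive for every concave partition with at most four columns, and four cannot be replaced by five.
\end{corollary}

\section{The commuting complex}\label{sec_complex}

Let $G=GL_l(\C)$, let $B$ be the group of lower triangular matrices, $\fb$ its Lie algebra, and $\fn$ the strictly lower triangular matrices. The weights of $\fn^*$ are the roots $e_i-e_j$ with $i<j$, and $Q^+$ denotes their $\N$-span. Write $\C_\ba$ for the one-dimensional $B$-module of weight $\ba$. For a bounded complex $M$ of rational $B$-modules, $H^\bullet(G/B,M)$ is the hypercohomology of the associated complex of sheaves. For any $G$-module $W$,
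\begin{equation}\label{eq_induction}
H^\bullet(B,W\otimes M)=\big(W\otimes H^\bullet(G/B,M)\big)^G .
\end{equation}

The \define{commuting complex} $R$ is the Koszul complex of the map $\fn\times\fn\to[\fn,\fn]$ sending $(X,Y)$ to $XY-YX$. If $U$ is the $GL_2$-module with character $q+t$, then
\[
R=\Sym(\fn^*\otimes U)\otimes\Lambda^\bullet\big([\fn,\fn]^*\otimes\Lambda^2U\big),
\]
with $\Lambda^k$ in cohomological degree $-k$. The differential commutes with $GL_2\times B$, and $R$ has finite dimension in each polynomial degree for $GL_2$.

\begin{lemma}\label{lemma_euler}
If $H^i(G/B,R\otimes\C_\bb)=0$ for all $i\ne0$, then $\bb$ is Schur positive.
\end{lemma}

\begin{proof}
The weights of $[\fn,\fn]^*$ are the $e_i-e_j$ with $i+1<j$. By the Borel--Weil--Bott theorem, the Euler characteristic of $H^\bullet(G/B,R\otimes\C_\bb)$ is therefore \eqref{def_H}. Under the hypothesis, it is the character of a $GL_2\times G$-module.
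\end{proof}

To prove such vanishing we forget the action of $GL_2$, and regard $R$ as a complex of modules over the functions of $X$ alone. Let $\cD:=D^b\Coh^B(\fn)$, which is also the $G$-equivariant derived category of $T^*(G/B)$. Tensor products in $\cD$ are derived. Put $\cO(\ba):=\C[\fn]\otimes\C_\ba$. Then $\Hom^\bullet(\cO(\bc),M)=H^\bullet(B,M\otimes\cO(-\bc))$. In particular, $\Hom^\bullet(\cO(\bc),\cO(\ba))$ is the cohomology of the part of weight $\bc-\ba$ in the Chevalley--Eilenberg complex $\Lambda^\bullet\fn^*\otimes\C[\fn]$. It is finite-dimensional, and
\begin{equation}\label{eq_exceptional}
\Hom^\bullet(\cO(\bc),\cO(\ba))=0\quad{\rm unless}\quad\bc-\ba\in Q^+,\qquad\End^\bullet(\cO(\ba))=\C .
\end{equation}
For finite $S\subset\Z^l$, let $\cD_S$ be the triangulated subcategory generated by the $\cO(\bc)$ with $\bc\in S$. By \eqref{eq_exceptional} it is generated by an exceptional collection, so it is admissible, and in particular thick. An \define{iterated extension} of given objects is one obtained from them by repeatedly taking middle terms of distinguished triangles. No shifts are allowed unless we say so.

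We use the reflection functors of Riche and Bezrukavnikov \cite{Riche,BR}, in the form recalled in \cite[\S3.1]{MR}. Let $s_i$ be the transposition $(i,i+1)$, and $P_i\supset B$ the corresponding minimal parabolic subgroup. There is an autoequivalence $\sT_i$ of $\cD$ such that:
\begin{enumerate}
\item[(R1)] $\sT_i(E\otimes M)\cong E\otimes\sT_iM$ for every finite-dimensional $P_i$-module $E$;
\item[(R2)] $\sT_i\cO(0)\cong\cO(0)$ and $\sT_i\cO(e_i)\cong\cO(e_{i+1})$;
\item[(R3)] for each $M$ there are an object $\sS_iM$ and distinguished triangles
\[
M\to\sT_iM\to\sS_iM\to M[1],\qquad \sS_iM\to\sT_i^{-1}M\to M\to \sS_iM[1].
\]
\end{enumerate}
Here $\sT_i$ is the functor with kernel $\cO_{Z'_s}(-\rho,\rho-\alpha)$ in \cite{MR}, and we ignore the $\mathbb{G}_m$-grading used there. Property (R1) is the projection formula, since $Z'_s$ lies in the fiber product over $G/P_i$. Property (R2) is a case of the lemma on line bundles in that section, and (R3) comes from the two exact sequences of kernels displayed there.

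\section{Orders on weights}\label{sec_orders}

Call $p\in\R^l$ \define{generic} if $p_i-p_j\notin\Z$ for all $i\ne j$. For such $p$ and $\ba,\bc\in\Z^l$, write $\bc\le_p\ba$ if $\ba-p$ majorizes $\bc-p$, that is, if
\[
\sum_i\phi(c_i-p_i)\le\sum_i\phi(a_i-p_i)\qquad\hbox{for all convex }\phi:\R\to\R .
\]
Equivalently, $\bc-p$ is in the convex hull of the permutations of $\ba-p$. This is a partial order, since $p$ is generic, and each element has finitely many below it. The order is unchanged when a constant is added to all the $p_i$. It is also preserved when $\ba$, $\bc$ and $p$ are simultaneously permuted, negated, or translated by an element of $\Z^l$.

\begin{definition}
The \define{costandard object} $\nabla^p_\ba$ is an object of $\cD$ such that
\begin{enumerate}
\item[(a)] $\nabla^p_\ba\cong\cO(\ba)$ in the quotient of $\cD$ by $\cD_S$, where $S=\{\bc\,|\,\bc<_p\ba\}$;
\item[(b)] $\Hom^\bullet(\cO(\bc),\nabla^p_\ba)=0$ unless $\bc\ge_p\ba$.
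\end{enumerate}
\end{definition}

Condition (a), with (b) for $\bc<_p\ba$ only, says that $\nabla^p_\ba$ is the projection of $\cO(\ba)$ to the right orthogonal of $\cD_S$. So $\nabla_\ba^p$ is unique if it exists, and it may be recognized by these weaker conditions. Clearly
\begin{equation}\label{eq_translate}
\nabla^p_\ba\otimes\cO(\bb)=\nabla^{p+\bb}_{\ba+\bb}.
\end{equation}
The next two lemmas give existence.

\begin{lemma}\label{lemma_dominant}
If $y=\ba-p$ satisfies $y_j<y_i+1$ for all $i<j$, then $\nabla^p_\ba=\cO(\ba)$.
\end{lemma}

\begin{proof}
By \eqref{eq_exceptional}, it is enough to show that $\ba+\beta\ge_p\ba$ for $\beta\in Q^+$. Given a convex $\phi$, set $\kappa_i:=\max_{j\ge i}\big(\phi(y_j)-\phi(y_j-1)\big)$. This sequence is weakly decreasing, and the hypothesis gives
\[
\phi(y_i)-\phi(y_i-1)\le\kappa_i\le\phi(y_i+1)-\phi(y_i).
\]
Hence $\phi(y_i+n)-\phi(y_i)\ge n\kappa_i$ for all $n\in\Z$. Therefore $\sum_i\big(\phi(y_i+\beta_i)-\phi(y_i)\big)\ge\sum_i\beta_i\kappa_i\ge0$.
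\end{proof}

\begin{lemma}\label{lemma_swap}
For each $i$ and each $k\in\Z$, there is an autoequivalence $\Phi_{i,k}$ of $\cD$, commuting with tensor products by $G$-modules, such that
\[
\Phi_{i,k}\nabla^p_\ba\cong\nabla^{s_ip}_{s_i\ba}\qquad{\rm whenever}\qquad\lfloor p_i-p_{i+1}\rfloor=k .
\]
One side exists if and only if the other does. Moreover $\Phi_{i,0}=\sT_i$.
\end{lemma}

\begin{proof}
Set $\Phi_{i,k}M:=\cO(ke_{i+1})\otimes\sT_i(\cO(-ke_i)\otimes M)$. By \eqref{eq_translate} we may assume $k=0$, so that $\delta:=p_i-p_{i+1}$ lies in $(0,1)$.

Write $n(\bc):=c_i-c_{i+1}$. The line $\ba+\Z(e_i-e_{i+1})$ is totally ordered by $\le_p$, according to the value of $|n(\bc)-\delta|$. Let $I_\ba$ be the set of elements $\bc\le_p\ba$ of this line. If $n(\ba)\le0$, it is given by $|n(\bc)|\le|n(\ba)|$. It is then the set of weights of an irreducible $P_i$-module $E$, and we put $M_\ba:=E\otimes\cO(0)$. If $n(\ba)>0$, it is given by $-n(\ba)<n(\bc)\le n(\ba)$. It is then the set of weights of $E\otimes\C_{e_i}$ for an irreducible $P_i$-module $E$, and we put $M_\ba:=E\otimes\cO(e_i)$.

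In both cases $M_\ba$ is an iterated extension of the $\cO(\bc)$ with $\bc\in I_\ba$, each occurring once. By (R1) and (R2), $\sT_iM_\ba$ is an iterated extension of the $\cO(s_i\bc)$ with $\bc\in I_\ba$, each occurring once. Let $S$ be a finite lower set for $\le_p$. By induction on $|S|$, the $M_\bc$ with $\bc\in S$ generate $\cD_S$, and their images generate $\cD_{s_iS}$. Thus $\sT_i\cD_S=\cD_{s_iS}$. For $S=\{\bc\,|\,\bc<_p\ba\}$, we also get $\sT_i\cO(\ba)\cong\sT_iM_\ba\cong\cO(s_i\ba)$ modulo $\cD_{s_iS}$. Since $s_i$ carries $\le_p$ to $\le_{s_ip}$, an object satisfies (a) and (b) for $(p,\ba)$ exactly when its image does for $(s_ip,s_i\ba)$.
\end{proof}

Now sort $\ba-p$ into decreasing order by adjacent swaps. The two lemmas show that $\nabla^p_\ba$ exists, and that it is the image of a line bundle under an autoequivalence. In particular $\End^\bullet(\nabla^p_\ba)=\C$. The swaps and the functors involved depend on $p$ only through the integers $\lfloor p_i-p_j\rfloor$, so $\nabla^p_\ba$ is locally constant in $p$. By (a) and (b), if $S$ is a finite lower set for $\le_p$, then the $\nabla^p_\ba$ with $\ba\in S$ form an exceptional collection generating $\cD_S$.

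\begin{lemma}\label{lemma_orthogonal}
The space $H^\bullet(B,\nabla^p_\ba\otimes\nabla^{-p}_{-\bc})$ is $\C$, in degree $0$, if $\ba=\bc$. It is zero otherwise.
\end{lemma}

\begin{proof}
The object $\nabla^{-p}_{-\bc}$ lies in the subcategory generated by the $\cO(-\bc')$ with $\bc'\le_p\bc$. By (b), the space vanishes unless $\bc\ge_p\ba$. By symmetry it vanishes unless $\ba\ge_p\bc$. For $\ba=\bc$, conditions (a) and (b) identify it with $\Hom^\bullet(\cO(\ba),\nabla^p_\ba)=\End^\bullet(\nabla^p_\ba)$.
\end{proof}

Statements of the following kind are known for exotic sheaves (see \cite{MR}); in type $A$ there is a short proof.

\begin{lemma}\label{lemma_tensor}
For $V=\C^l$, the object $V\otimes\nabla^p_\ba$ is an iterated extension of the $\nabla^p_{\ba+e_j}$, for $1\le j\le l$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma_swap} we may assume that $\ba-p$ is decreasing. Lemma~\ref{lemma_dominant} then applies to $\ba$ and to each $\ba+e_j$. So the statement is that $V\otimes\cO(\ba)$ is an iterated extension of the $\cO(\ba+e_j)$, which is clear.
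\end{proof}

\begin{lemma}\label{lemma_wall}
Let $p$ and $\tilde p$ be generic, with $\tilde p-p$ weakly decreasing. Then $\nabla^{\tilde p}_\ba$ is an iterated extension of objects $\nabla^p_\bc[n]$ with $n\ge0$.
\end{lemma}

\begin{proof}
By local constancy, we may assume that $\tilde p-p$ is strictly decreasing, and that the segment from $p$ to $\tilde p$ crosses the walls $p_i-p_j\in\Z$ one at a time. Along it, $p_i-p_j$ increases for all $i<j$. So it suffices to treat $p=p^-$ and $\tilde p=p^+$, where $p^\pm=p^0\pm\epsilon(e_i-e_j)$, the number $\epsilon>0$ is small, and $i<j$ is the only pair with $p^0_i-p^0_j\in\Z$. Write $\nabla^\pm$ for $\nabla^{p^\pm}$.

A swap of two adjacent coordinates, other than the two special ones with each other, is performed by the same functor $\Phi$ for $p^+$ and for $p^-$. Using such swaps and \eqref{eq_translate}, we may assume that $j=i+1$ and $p^0_i=p^0_{i+1}$. Then $p^-=s_ip^+$, and $\sT_i\nabla^+_\ba\cong\nabla^-_{s_i\ba}$ for all $\ba$.

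If $a_i\ge a_{i+1}$, such swaps suffice to sort $\ba-p^0$ into weakly decreasing order. By Lemma~\ref{lemma_dominant}, they carry $\nabla^+_\ba$ and $\nabla^-_\ba$ to the same line bundle. Hence $\nabla^+_\ba\cong\nabla^-_\ba$.

If $a_i<a_{i+1}$, let $M:=\nabla^+_{s_i\ba}\cong\nabla^-_{s_i\ba}$. Then $\nabla^-_\ba\cong\sT_iM$ and $\nabla^+_\ba\cong\sT_i^{-1}M$. By (R3), $\sT_i^{-1}M$ is an extension of $\sS_iM$ and $M$, while $\sS_iM$ is an extension of $\sT_iM$ and $M[1]$.
\end{proof}

\begin{proposition}\label{prop_pairing}
Let $p$ and $\tilde p$ be generic, and $\ba,\bc\in\Z^l$. The space $H^i(G/B,\nabla^{\tilde p}_\ba\otimes\nabla^{-p}_{\bc})$ vanishes for all $i\ne0$ if $\tilde p-p$ is constant. It vanishes for all $i>0$ if $\tilde p-p$ is weakly decreasing.
\end{proposition}

\begin{proof}
In the first case we may take $\tilde p=p$. Every irreducible $G$-module is a direct summand of some $W=V^{\otimes k}\otimes\det^{-r}$. By Lemma~\ref{lemma_tensor} and \eqref{eq_translate}, $W\otimes\nabla^p_\ba$ is an iterated extension of objects $\nabla^p_{\ba'}$. By Lemma~\ref{lemma_orthogonal}, $H^i(B,W\otimes\nabla^p_\ba\otimes\nabla^{-p}_\bc)=0$ for $i\ne0$, and we conclude with \eqref{eq_induction}. The second case follows from the first and Lemma~\ref{lemma_wall}.
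\end{proof}

\section{A Cauchy filtration}\label{sec_cauchy}

Set $m:=l-1$, and write $B_m$, $\fb_m$, $\fn_m$ for the analogues of $B$, $\fb$, $\fn$ in size $m$. For a lower triangular matrix $X$ of size $l$, let $X'$ and $X''$ be its upper left and lower right $m\times m$ corners. These define maps of quotient stacks $\pi',\pi'':\fn/B\to\fn_m/B_m$. Taking the lower left $m\times m$ corner identifies $Y\in\fn$ with a matrix $Z\in\fb_m$. The lower left corner of $XY-YX$ is then $X''Z-ZX'$.

Now treat $X',X''\in\fn_m$ and $Z\in\fb_m$ as independent variables, and let $\cK$ be the Koszul complex of the equation $X''Z-ZX'=0$, which takes values in $\fn_m$. An element $(g',g'')$ of $B_m\times B_m$ conjugates $X'$ by $g'$ and $X''$ by $g''$, and sends $Z$ to $g''Zg'^{-1}$. Thus the entry $Z_{ji}$, and the Koszul generator $\xi_{ji}$, have weight $(e_i,-e_j)$. Giving both degree one, we get $\cK=\bigoplus_{d\ge0}\cK_d$. Each $\cK_d$ is a bounded complex of equivariant free modules of finite rank on $\fn_m\times\fn_m$, and
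\begin{equation}\label{eq_pullback}
R=\bigoplus_{d\ge0}(\pi',\pi'')^*\cK_d .
\end{equation}

\begin{lemma}\label{lemma_localize}
For $\bc\in\N^m$, the inclusion $\cK\otimes\C_\bc\to\cK[\det Z^{-1}]\otimes\C_\bc$ induces an isomorphism on the cohomology of the second factor $B_m$.
\end{lemma}

\begin{proof}
We invert the semi-invariants $Z_{11},\ldots,Z_{mm}$ one at a time. At step $k$, filter the cokernel by the order of the pole along $Z_{kk}=0$. The graded pieces are $Q\cdot Z_{kk}^{-r}$ for $r\ge1$, where $Q$ is the restriction of $\cK$ to
\[
\Sigma:=\{Z_{11}\cdots Z_{k-1,k-1}\ne0,\ Z_{kk}=0\}.
\]
We must show that $H^\bullet(B_m,Q\cdot Z_{kk}^{-r}\otimes\C_\bc)=0$.

Let $L\subset B_m$ and $\Sigma_0\subset\Sigma$ be defined by the vanishing of the entries below the diagonal in the first $k-1$ columns, of $g''$ and of $Z$ respectively. Gaussian elimination gives $\Sigma\cong B_m\times^L\Sigma_0$. As $B_m/L$ is affine, Shapiro's lemma lets us replace $B_m$ by $L$, and $Q$ by its restriction to $\Sigma_0$.

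On $\Sigma_0$, the equations in the columns $i<k$ read $X''_{ji}Z_{ii}=(ZX')_{ji}$. They span an $L$-stable space, and they eliminate the variables $X''_{ji}$ with $i<k$. So the restriction of $Q$ is quasi-isomorphic to a Koszul complex generated by
\[
\hbox{the entries of }X',\qquad Z_{ii}^{\pm1}\ \ (i<k),\qquad Z_{ji}\ \ (j\ge i\ge k,\ j>k),\qquad X''_{ji},\ \xi_{ji}\ \ (j>i\ge k).
\]
Consider the $k$-th coordinate of the weight for the second factor. It is nonnegative on all these generators. It is also nonnegative on the Chevalley--Eilenberg generators for the unipotent radical of $L$, whose weights are $e_i-e_j$ with $j>i\ge k$. On $Z_{kk}^{-r}\otimes\C_\bc$ it is $r+c_k>0$. So the complex computing the cohomology has no vector of weight zero, and the cohomology vanishes.
\end{proof}

\begin{proposition}\label{prop_cauchy}
Let $p\in(0,1)^m$ be generic. Then $\cK_d$ is an iterated extension of the objects $\nabla^p_\ba\boxtimes\nabla^{-p}_{-\ba}$, where $\ba$ runs over $\Lambda_d:=\{\ba\in\N^m\,|\,|\ba|=d\}$.
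\end{proposition}

\begin{proof}
We have $\ba\in\N^m$ exactly when all entries of $\ba-p$ exceed $-1$. Hence $\Lambda_d$ is a lower set for $\le_p$, and $-\Lambda_d$ is one for $\le_{-p}$. The terms of $\cK_d$ are iterated extensions of line bundles $\cO(\ba)\boxtimes\cO(-\bc)$ with $\ba,\bc\in\Lambda_d$. So $\cK_d$ lies in the subcategory generated by the exceptional collection $\nabla^p_\ba\boxtimes\nabla^{-p}_{-\bc}$, with $\ba,\bc\in\Lambda_d$. It is therefore an iterated extension of objects $E_{\ba\bc}\otimes(\nabla^p_\ba\boxtimes\nabla^{-p}_{-\bc})$, one for each pair, where the $E_{\ba\bc}$ are graded vector spaces. By Lemma~\ref{lemma_orthogonal},
\[
E_{\ba\bc}=H^\bullet\big(B_m\times B_m,\ (\nabla^{-p}_{-\ba}\boxtimes\nabla^p_\bc)\otimes\cK_d\big).
\]
We may replace $\cK_d$ by $\cK$ here, since the center of $B_m$ acts nontrivially on the other summands of the tensor product. As $\nabla^p_\bc\in\cD_{\Lambda_d}$, Lemma~\ref{lemma_localize} then lets us replace $\cK$ by $\cK[\det Z^{-1}]$. This last complex resolves the ring of functions on
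\[
\{Z\in B_m,\ X''=ZX'Z^{-1}\}\cong(B_m\times B_m)\times^{B_m}\fn_m .
\]
By Shapiro's lemma, $E_{\ba\bc}=H^\bullet(B_m,\nabla^{-p}_{-\ba}\otimes\nabla^p_\bc)$. This is $\C$ in degree $0$ if $\ba=\bc$, and zero otherwise.
\end{proof}

\begin{lemma}\label{lemma_corner}
Let $p\in(0,1)^m$ and $p_0,p_l>0$, with $(p_0,p)$ and $(p,p_l)$ generic. For $\ba\in\N^m$,
\[
\pi'^*\nabla^p_\ba\cong\nabla^{(p,p_l)}_{(\ba,0)}\qquad{\rm and}\qquad\pi''^*\nabla^{-p}_{-\ba}\cong\nabla^{-(p_0,p)}_{(0,-\ba)}.
\]
\end{lemma}

\begin{proof}
We have $\pi'^*\cO(\bc)=\cO(\bc,0)$. The functor $\pi'^*$ is fully faithful on the subcategory generated by line bundles, because a Chevalley--Eilenberg cochain whose weight has last coordinate $0$ involves no variable from the last row. Also, $(\bc,0)<(\ba,0)$ for the order attached to $(p,p_l)$ exactly when $\bc<_p\ba$. So $\pi'^*\nabla^p_\ba$ satisfies (a).

It remains to show that $\Hom^\bullet(\cO(\bc,c_l),\pi'^*\nabla^p_\ba)=0$ when $(\bc,c_l)<(\ba,0)$. All entries of $(\ba,0)-(p,p_l)$ exceed $-p_l-1$. By majorization so does $c_l-p_l$, whence $c_l\ge0$. If $c_l=0$ we use full faithfulness. If $c_l>0$ we use \eqref{eq_exceptional}, since the elements of $Q^+$ have last coordinate at most $0$.

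The second statement is proved in the same way. All entries of $(0,-\ba)+(p_0,p)$ are less than $p_0+1$, so $(c_0,\bc)<(0,-\ba)$ forces $c_0\le0$, while the elements of $Q^+$ have first coordinate at least $0$.
\end{proof}

\section{Schur positivity}\label{sec_positive}

\begin{theorem}\label{thm_vanishing}
If $\bb$ has a convex profile, then $H^i(G/B,R\otimes\C_\bb)=0$ for all $i>0$. If it has a linear profile, this holds for all $i\ne0$.
\end{theorem}

\begin{proof}
Take a profile satisfying \eqref{generic_profile}, and set $p_i:=h_i+1-\gamma_i$ for $0\le i\le l$. Then $p_1,\ldots,p_m$ lie in $(0,1)$, both $p_0$ and $p_l$ are positive, and no difference $p_i-p_j$ with $i\neq j$ is an integer. Put
\[
p^{\rm left}:=(p_0,\ldots,p_{l-1}),\qquad p^{\rm right}:=(p_1,\ldots,p_l)+\bb .
\]
By Proposition~\ref{prop_cauchy}, Lemma~\ref{lemma_corner} and \eqref{eq_translate}, each summand of \eqref{eq_pullback}, tensored with $\C_\bb$, is an iterated extension of objects
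\[
\nabla^{p^{\rm right}}_{(\ba,0)+\bb}\otimes\nabla^{-p^{\rm left}}_{(0,-\ba)},\qquad\ba\in\N^m .
\]
Now $p^{\rm right}_i-p^{\rm left}_i=b_i+p_i-p_{i-1}=\gamma_{i-1}-\gamma_i=\theta_i$. The result follows from Proposition~\ref{prop_pairing}.
\end{proof}

With Lemma~\ref{lemma_euler}, this proves Theorem~\ref{thm_line}. For a convex profile, only cohomology in negative degrees can spoil positivity. We rule it out in finite type by duality. Let $P\supseteq B$ be a block lower triangular group, with Lie algebra $\fp$.

\begin{lemma}\label{lemma_relative}
Suppose that $\bb$ has a profile, not necessarily convex, whose slopes are constant on each block of $P$. Then $R^i\Ind_B^P(R\otimes\C_\bb)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $\eta\in\Z^l$ be constant on blocks, and strictly decreasing from each block to the next. It defines an ample line bundle on $G/P$. Adding $N\eta$ to $\bb$ adds $N\eta$ to the slopes, so $\bb+N\eta$ has a convex profile for large $N$. Fix a polynomial degree for $GL_2$, and let $E^i$ be the corresponding part of $R^i\Ind_B^P(R\otimes\C_\bb)$. It is a finite-dimensional $P$-module. By Serre's theorems, for large $N$ the corresponding part of $H^i(G/B,R\otimes\C_{\bb+N\eta})$ is $H^0(G/P,E^i\otimes\C_{N\eta})$, and this vanishes only if $E^i=0$. Now apply Theorem~\ref{thm_vanishing}.
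\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_finite}]
The complex $R\otimes\C_\bb$ defines a perfect complex $\mathcal{R}_\bb$ on the smooth variety $\mathcal{X}:=P\times^B(\fn\times\fn)$. Let $\cF_\bb$ be its derived direct image under the proper map $\mathcal{X}\to\fp\times\fp$. The global sections of $\cF_\bb$ are $R\Ind_B^P(R\otimes\C_\bb)$.

The cohomology sheaves of $\cF_\bb$ are supported on the variety of commuting pairs of nilpotent elements of $\fp$. This variety has dimension at most $d:=\dim P-1$, by the usual count (see \cite{BB}). Indeed, $X$ runs over finitely many orbits, and $Y$ lies in the trace zero part of the centralizer of $X$ in $\fp$, which has codimension one in that centralizer.

Let $\mathbb{D}$ denote Grothendieck duality, normalized so that $\mathbb{D}\cO=\omega[\dim]$ on a smooth variety. Let $2\rho$ be the sum of the roots $e_i-e_j$ with $i<j$, and $2\rho_P$ the sum of those with $i$ and $j$ in the same block. The canonical bundle of $\mathcal{X}$ has weight $4\rho-2\rho_P$. The dual of the Koszul complex is $R\otimes\det[\fn,\fn]$, shifted by $-\dim[\fn,\fn]$, and $\det[\fn,\fn]$ has weight $e_1-e_l-2\rho$. Finally $\dim\mathcal{X}-\dim[\fn,\fn]=d$. Since $\mathbb{D}$ commutes with proper direct image, we get
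\[
\mathbb{D}\cF_\bb\cong\cF_{\bb^*}[d],\qquad{\rm where}\qquad\bb^*:=-\bb+e_1-e_l+(2\rho-2\rho_P).
\]

Let $\gamma$ be the given exact profile, chosen to satisfy \eqref{generic_profile}. Then $\lfloor-\gamma_i\rfloor=-h_i-1$ for all $i$. The heights of $-\bb+e_1-e_l$ are $-h_i-1$ for $0<i<l$, and $-h_i$ for $i=0,l$. So $-\gamma$ is a profile of $-\bb+e_1-e_l$. As $2\rho-2\rho_P$ is constant on blocks, Lemma~\ref{lemma_relative} applies to $\bb^*$. Hence $\mathbb{D}\cF_\bb$ has cohomology only in degrees $\le-d$.

The dual of a coherent sheaf whose support has dimension at most $d$ lives in degrees $\ge-d$. Applying this to the cohomology sheaves of $\mathbb{D}\cF_\bb$, we see that $\cF_\bb\cong\mathbb{D}\mathbb{D}\cF_\bb$ lives in degrees $\ge0$. Inducing from $P$ to $G$, we obtain $H^i(G/B,R\otimes\C_\bb)=0$ for $i<0$. Theorem~\ref{thm_vanishing} gives the vanishing for $i>0$, and Lemma~\ref{lemma_euler} concludes the proof.
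\end{proof}

\section{Negative coefficients}\label{sec_negative}

This section is elementary, and independent of Sections~\ref{sec_complex}--\ref{sec_positive}. Let $\bb\in\N^l$, and put $\zeta(x):=(1-x)(1-qtx)/\big((1-qx)(1-tx)\big)$. The orthogonality of characters, applied to \eqref{def_H}, gives the constant term formula of \cite[Prop.~7.2.1]{BHMPS}:
\begin{equation}\label{eq_constant_term}
\Cat_\tau(q,t)=[z^0]\ z^\bb\,\prod_{i=1}^l\frac1{1-1/z_i}\ \prod_{i=1}^{l-1}\frac1{1-qt\,z_i/z_{i+1}}\ \prod_{i<j}\zeta(z_i/z_j).
\end{equation}
For $|q|,|t|<1$, this is an integral over the torus $|z_i|=2$. It is unchanged by appending a zero to $\bb$, since the expression is then a power series in the inverse of the new variable.

\subsection{A sum over tableaux}
We identify the cell $(i,j)\in\N^2$ with the monomial $q^it^j$. Let $\Add(\lambda)$ and $\Rem(\lambda)$ be the sets of cells that can be added to, or removed from, a partition $\lambda$ in Young's lattice. A standard tableau $T$ of size $l$ is a list of cells $z_1=1,z_2,\ldots,z_l$ such that each $\lambda^k:=\{z_1,\ldots,z_k\}$ is a partition. We write $z(T)^\bb:=\prod_kz_k^{b_k}$, and set
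\begin{equation}\label{def_W}
W_T:=\prod_{k=2}^l\frac{\prod_{w\in\Rem(\lambda^{k-1}),\ w\ne z_{k-1}}(1-qt\,w/z_k)}{\prod_{w\in\Add(\lambda^{k-1}),\ w\ne z_k}(1-w/z_k)} .
\end{equation}
The following formula is known \cite{GN,GHSR}. We recall its proof to fix conventions. It also shows that $b_1$ plays no role.

\begin{lemma}\label{lemma_tableaux}
We have $\Cat_\tau(q,t)=\sum_Tz(T)^\bb\,W_T$, summed over standard tableaux of size $l$.
\end{lemma}

\begin{proof}
Take $q$ and $t$ generic, and integrate \eqref{eq_constant_term} in the order $z_1,z_2,\ldots$, by residues inside $|z_k|=2$. Factors involving later variables have no pole there. The first step sets $z_1=1$. Suppose that $z_1,\ldots,z_{k-1}$ have been set to the cells of a standard tableau of shape $\lambda$. From the identity $1-(1-q)(1-t)\sum_{w\in\lambda}w=\sum_{w\in\Add(\lambda)}w-qt\sum_{w\in\Rem(\lambda)}w$ we get
\[
\frac1{1-1/z_k}\prod_{w\in\lambda}\zeta(w/z_k)=\frac{\prod_{w\in\Rem(\lambda)}(1-qt\,w/z_k)}{\prod_{w\in\Add(\lambda)}(1-w/z_k)}.
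\]
The factor $1/(1-qt\,z_{k-1}/z_k)$ cancels the term $w=z_{k-1}$ of the numerator. There is no pole at $z_k=0$, because $|\Add(\lambda)|=|\Rem(\lambda)|+1$ and $b_k\ge0$. The poles are thus the cells of $\Add(\lambda)$, and their residues give the $k$-th factor of \eqref{def_W}.
\end{proof}

Give $q$ and $t$ positive integer weights, and let $\nu$ be the valuation on $\mathbb{Q}(q,t)$ that returns the lowest weight of a polynomial. Assume that the $l$ lightest cells satisfy $\nu(z_1)<\cdots<\nu(z_l)$, and that every other cell is strictly heavier than $z_l$. They form a standard tableau $T_0$. Each factor of $W_{T_0}$ is $(1-g)^{\pm1}$, where $g$ is the ratio to $z_k$ of a cell outside $\lambda^k$. So $\nu(g)>0$, and we expand $W_{T_0}$ as a series in these monomials.

\begin{lemma}\label{lemma_vertex}
If $b_k-b_{k+1}\ge N$ for $2\le k\le l$, with $N>0$, then $\Cat_\tau/z(T_0)^\bb$ and $W_{T_0}$ have the same terms of weight less than $N$.
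\end{lemma}

\begin{proof}
We first check that $\nu(W_T)\ge0$ for every $T$. For a Laurent monomial $g\ne1$, we have $\nu(1-g)=\min(0,\nu(g))$. Along the border of $\lambda^{k-1}$, each removable cell $w$ lies between two consecutive addable cells, and both of them divide $qtw$. Match $w$ with the one on the side away from $z_k$, say $w'$. This is a bijection from $\Rem(\lambda^{k-1})$ to $\Add(\lambda^{k-1})\setminus\{z_k\}$, and $\nu(1-qt\,w/z_k)\ge\nu(1-w'/z_k)$. The one denominator left over in the $k$-th factor also contributes nonnegatively.

Next, let $\sigma_k(T):=\nu(z_1)+\cdots+\nu(z_k)$, so that $\nu(z(T)^\bb)=\sum_{k\geq 2}(b_k-b_{k+1})\,\sigma_k(T)$. We have $\sigma_k(T)\ge\sigma_k(T_0)$, with strict inequality for some $k\geq2$ if $T\ne T_0$. So each term of Lemma~\ref{lemma_tableaux} with $T\neq T_0$ has valuation at least $\nu(z(T_0)^\bb)+N$.
\end{proof}

To prove Theorem~\ref{thm_negative}, it is thus enough to find one negative coefficient in one series $W_{T_0}$, for each $l\ge6$.

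\subsection{Five columns}
Let $l=6$, $\nu(q)=3$ and $\nu(t)=5$. Then $T_0=(1,q,t,q^2,qt,q^3)$, with weights $0,3,5,6,8,9$, and the next cell $t^2$ has weight $10$. Put $u:=t/q$ and $v:=q^2/t$, so that $t=u^2v$, $\nu(u)=2$ and $\nu(v)=1$. The factors of \eqref{def_W} for $k=2,\ldots,6$ are
\[
\frac1{1-u},\qquad\frac1{1-v},\qquad\frac{1-t}{(1-u)(1-u^2)},\qquad\frac{1-t}{(1-u)(1-v)},\qquad\frac{1-t}{(1-u)(1-u/v)} .
\]
Hence
\[
W_{T_0}=\frac1{(1-u)^4(1-u^2)}\cdot\frac{f(v)}{1-u/v},\qquad{\rm where}\qquad f(v):=\frac{(1-u^2v)^3}{(1-v)^2}.
\]
The coefficient of $v^1$ in $f(v)\sum_{k\ge0}(u/v)^k$ is $(f(u)-f(0))/u$. Since $f(u)=(1-u)(1+u+u^2)^3$, we find
\begin{equation}\label{eq_slice}
[v^1]\,W_{T_0}=\frac1u\left(\frac{(1+u+u^2)^3}{(1-u)^3(1-u^2)}-\frac1{(1-u)^4(1-u^2)}\right).
\end{equation}
The second term has the pole of higher order at $u=1$, so the coefficients are eventually negative. To get an explicit one, we use
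\begin{align*}
[u^n]\,\frac1{(1-u)^3(1-u^2)}&=\left\lfloor\frac{(n+2)(n+4)(2n+3)}{24}\right\rfloor,\\
[u^n]\,\frac1{(1-u)^4(1-u^2)}&=\frac{(n+2)(n+4)(n^2+6n+6)}{48}\qquad(n\ \hbox{even}).
\end{align*}
For $n=100,99,\ldots,94$, the first expression takes the values
\[
89726,\quad87125,\quad84575,\quad82075,\quad79625,\quad77224,\quad74872 .
\]
Combining these with the coefficients $1,3,6,7,6,3,1$ of $(1+u+u^2)^3$ gives $2217370$. The second expression equals $2343926$ at $n=100$. By \eqref{eq_slice},
\[
[u^{99}v]\,W_{T_0}=2217370-2343926=-126556 .
\]
As $\nu(u^{99}v)=199$, Lemma~\ref{lemma_vertex} applies with $N=200$. For $\bb=(1200,1000,800,600,400,200)$, we have $z(T_0)^\bb=q^{3200}t^{1200}$, and multiplying by $u^{99}v=q^{-97}t^{98}$ gives $q^{3103}t^{1298}$. This proves Theorem~\ref{thm_negative} for $l=6$.

\subsection{Six or more columns}
Let $l\ge7$, $\nu(q)=l$ and $\nu(t)=l+1$. Then $T_0$ lists cells by increasing total degree, and within each degree by increasing power of $t$:
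\[
1;\quad q,\ t;\quad q^2,\ qt,\ t^2;\quad q^3,\ q^2t,\ \ldots
\]
When $z_k$ is added, all cells of smaller degree are present. So every addable cell has degree at least $\deg z_k$, and every removable cell has degree at least $\deg z_k-1$. It follows that the monomials in the numerator of $W_{T_0}$ have positive total degree, and those in the denominator have nonnegative total degree. If $z_k=q^it^j$, exactly $i$ denominators of the $k$-th factor have degree zero, namely $1-u,\ldots,1-u^i$.

The part of $W_{T_0}$ of total degree zero is therefore a product $W^0$ of $M$ factors of the form $1/(1-u^r)$, where $M$ is the sum of the first $l$ terms of
\[
0;\quad1,0;\quad2,1,0;\quad3,2,1,0;\quad4,3,2,1,0;\quad\ldots
\]
For $l=7,8,9,10$ we get $M=7,9,10,10$. In each later group, the first $r$ terms add up to at least $r$. Hence $M\ge l$.

Suppose that all coefficients of $W_{T_0}$ were nonnegative. Substituting $q=s^l$ and $t=s^{l+1}$, we would have $W_{T_0}\ge W^0>0$ for $0<s<1$. But each of the $l-1$ factors of \eqref{def_W} has exactly one more term in its denominator than in its numerator. So $W_{T_0}$ has a pole of order $l-1$ at $s=1$, whereas $W^0$ has a pole of order $M\ge l$. This is a contradiction. Thus $W_{T_0}$ has a negative coefficient, and any $N_l$ larger than the weight of its monomial completes the proof of Theorem~\ref{thm_negative}.\qed

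\subsection*{Note}
The threshold $l=6$ is where $B$ first has infinitely many orbits on $\fn$. That commuting varieties and flag Hilbert schemes can exceed their expected dimension is known \cite{BB,GNR}; by Theorems~\ref{thm_negative} and~\ref{thm_vanishing}, negative cohomology then survives in the Euler characteristic. We do not know whether every $P$ of infinite type admits a counterexample to the conclusion of Theorem~\ref{thm_finite}. Our proof of Theorem~\ref{thm_line} gives no combinatorial rule for the multiplicities of the $s_\lambda(q,t)$, and it does not address the extension to more than two parameters proposed in \cite{BM}.

\end{document}
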